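\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\defi}[1]{\textsf{#1}}

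\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{notation}[theorem]{Notation}

\title[Approximate Ulrich bundles]{Ulrich bundles can be approximated with bounded error and still fail to exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth complex projective surface with a very ample divisor that has no Ulrich bundle, although it carries vector bundles of unbounded rank that are Ulrich up to a bounded error. Its completed cone has a lim Cohen--Macaulay sequence but no small Cohen--Macaulay module. Its cone of cohomology tables is dense in that of the plane without being equal to it. We also construct a smooth family of surfaces in which Ulrich bundles exist on a Zariski dense set of fibers, but not on the very general fiber. These results follow from a universality theorem: every finitely presented complex algebra is the coefficient ring of an Ulrich bundle on a smooth surface which has an ordinary Ulrich bundle only if the algebra has a nonzero finite-dimensional module. The proof forces flatness through equality in the Bogomolov inequality and records the relations of the algebra in a tower of double covers.
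\end{abstract}

\maketitle

\section{Introduction}

The existence problem of Eisenbud and Schreyer for Ulrich sheaves \cite{ES03} has a negative answer over $\CC$, by examples of Anghel and Lopez \cite{Anghel,Lopez}. Coskun and Nuer proved that on an integral Cohen--Macaulay variety the answer becomes positive for all large multiples of the polarization \cite{CN}. We study what decides existence for a given polarization, and in particular whether good approximate solutions are enough.

\begin{definition}
Let $X$ be a smooth complex projective surface and let $H$ be an ample divisor. A nonzero vector bundle $E$ is \defi{Ulrich} if $E(-H)$ and $E(-2H)$ have no cohomology. It is \defi{arithmetically Cohen--Macaulay} (ACM) if $H^1(E(tH))=0$ for all $t\in\ZZ$. Write $\widehat R(X,H)$ for the completion of $\bigoplus_{t\ge0}H^0(X,\OO_X(tH))$ at its irrelevant ideal. A \defi{small Cohen--Macaulay module} over this ring is a nonzero finitely generated module of depth three.
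\end{definition}

If $\pi:X\to\PP^2$ is finite and $\pi^*\OO(1)=\OO_X(H)$, then $E$ is Ulrich exactly when $\pi_*E$ is trivial. Ulrich bundles are ACM, and the twisted sections of an ACM bundle give a small Cohen--Macaulay module.

For many applications a sequence of approximations can replace a single bundle or module. In a lim Ulrich or lim Cohen--Macaulay sequence, the cohomology that ought to vanish is only required to be negligible compared with the rank. Ma used lim Ulrich sequences to prove cases of Lech's conjecture \cite{Ma}. Iyengar, Ma and Walker constructed them on projective varieties in positive characteristic and applied them to cones of cohomology tables \cite{IMW}. Lim Cohen--Macaulay sequences were developed by Bhatt, Hochster and Ma \cite{BHM}. On smooth surfaces in positive characteristic, Pine has shown that Ulrich bundles themselves always exist \cite{Pine}.

The complex counterexamples rest on an inequality. If $H^2$ is smaller than the signature $\sigma(X)=K_X^2-8\chi(\OO_X)$, then there are no Ulrich bundles and no ACM bundles \cite{Anghel,AnghelACM}. Under further numerical hypotheses, Chen and OpenAI carried this obstruction over to small Cohen--Macaulay modules \cite{Chen,OAI}; see \cite{AnghelSurvey} for a survey. In these examples the unwanted cohomology grows linearly with the rank, and Anghel and Chindea use this to exclude approximate solutions as well \cite{AC}. This leaves open whether an obstruction to Ulrich bundles must also obstruct their approximations. Our main theorem shows that it need not.

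\begin{theorem}\label{thm-main}
There are a smooth complex projective surface $X$, a very ample divisor $H$ and a finite linear projection $\pi:X\to\PP^2$ with the following properties.
\begin{enumerate}
\item The ring $\widehat R(X,H)$ has no small Cohen--Macaulay module. In particular, $(X,H)$ has no ACM bundle and no Ulrich bundle.
\item There are vector bundles $E_j$ on $X$ such that
\[
\pi_*E_j\cong\OO_{\PP^2}^{\oplus a_j}\oplus B_j,
\]
where $a_j\to\infty$ and the vector bundles $B_j$ form a bounded family.
\end{enumerate}
\end{theorem}

Thus $\rk E_j\to\infty$, while $\sum_t h^1(E_j(tH))$ and all the cohomology of $E_j(-H)$ and $E_j(-2H)$ stay bounded. The $E_j$ form a lim Ulrich sequence, and their modules of twisted sections form a lim Cohen--Macaulay sequence. Consequently, no condition that follows from the existence of a lim Ulrich sequence is sufficient for the existence of an Ulrich bundle.

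The obstruction in Theorem~\ref{thm-main} is that the Weyl algebra has no nonzero finite-dimensional module. Any other finitely presented algebra can take its place. All algebras are associative and unital.

\begin{theorem}\label{thm-universal}
Let $\Lambda$ be a finitely presented $\CC$-algebra. There are a smooth complex projective surface $X$, a very ample divisor $H$, a finite linear projection $\pi:X\to\PP^2$ and a homomorphism of $\OO_{\PP^2}$-algebras
\[
\kappa:\pi_*\OO_X\longrightarrow\Mat_N(\Lambda)\otimes\OO_{\PP^2}\qquad(N\ge1)
\]
such that the following are equivalent.
\begin{enumerate}
\item $\Lambda$ has a nonzero finite-dimensional module.
\item $(X,H)$ has an Ulrich bundle.
\item $(X,H)$ has an ACM bundle.
\item $\widehat R(X,H)$ has a small Cohen--Macaulay module.
\end{enumerate}
\end{theorem}

We regard $\kappa$ as an Ulrich bundle with coefficients in $\Lambda$. It turns finite-dimensional modules into Ulrich bundles, and almost invariant subspaces of infinite-dimensional modules into approximations.

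Let $C(X,H)$ be the rational cone spanned by the cohomology tables of coherent sheaves on $X$. Pushforward gives $C(X,H)\subseteq C(\PP^2,\OO(1))$, with equality exactly when an Ulrich bundle exists \cite[Theorem~4.2]{ES11}.

\begin{corollary}\label{cor-cone}
For the surface of Theorem~\ref{thm-main}, $C(X,H)$ is a proper subcone of $C(\PP^2,\OO(1))$ that is dense for entrywise convergence.
\end{corollary}

\begin{proof}
For a coherent sheaf $G$ on $\PP^2$ we have $\pi_*(E_j\otimes\pi^*G)=G^{\oplus a_j}\oplus(B_j\otimes G)$. After division by $a_j$, its table converges to that of $G$.
\end{proof}

Approximate solutions also give no bound for the multiple of the polarization in the theorem of Coskun and Nuer.

\begin{corollary}\label{cor-multiples}
For every $k\ge1$ there is a smooth surface $X'$ with an ample and globally generated divisor $L$ that satisfies part~(2) of Theorem~\ref{thm-main}, but has no Ulrich bundle for any of $L,2L,\ldots,kL$.
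\end{corollary}

\begin{proof}
Let $\pi':X'\to\PP^2$ be the base change of $\pi$ by a general endomorphism $\phi$ of $\PP^2$ with $\phi^*\OO(1)=\OO(k)$, and put $L=\pi'^*\OO(1)$. The surface $X'$ is smooth and connected by \cite{Kleiman,FH}, and $H$ pulls back to $kL$. The pullback of $E_j$ has direct image $\OO^{\oplus a_j}\oplus\phi^*B_j$. Suppose that $E$ is Ulrich for $mL$ with $m\le k$. Castelnuovo--Mumford regularity, applied to $\pi'_*E$ and its Serre dual, gives $H^1(E(tL))=0$ for $t\ge-m$ and for $t\le-2m$. Hence the direct image of $E(-mL)$ on $X$ is ACM for $H$, a contradiction.
\end{proof}

\begin{corollary}\label{cor-family}
There is a smooth projective family of very amply polarized surfaces over an irreducible complex variety such that a Zariski dense set of fibers have Ulrich bundles, while the completed section ring of a very general fiber has no small Cohen--Macaulay module.
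\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm-universal} to $\Lambda=\CC\langle g^{\pm1},h^{\pm1}\rangle/(gh-\lambda hg)$ with $\lambda$ transcendental. Taking determinants shows that $\Lambda$ has no nonzero finite-dimensional module. Spread out $X$, $H$, $\pi$ and $\kappa$ over a finitely generated $\overline{\mathbb Q}[\lambda^{\pm1}]$-subalgebra of $\CC$. The points where $\lambda$ specializes to a root of unity are Zariski dense. There the specialized algebra has a finite-dimensional module, which $\kappa$ turns into an Ulrich bundle. A very general complex fiber is conjugate to $(X,H)$ under an automorphism of $\CC$.
\end{proof}

The surfaces we construct are of general type. This suggests the following problem.

\begin{problem}
Does a lim Ulrich sequence on a smooth complex variety with nef anticanonical class imply the existence of an Ulrich bundle?
\end{problem}

\subsection*{The strategy of the proof}
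When $H^2=\sigma(Y)$, Anghel's computation forces every Ulrich bundle on $Y$ to be projectively flat. Let $X\to Y$ be a finite cover. An Ulrich bundle on $X$ pushes forward to an Ulrich bundle $F$ on $Y$. If the cover splits into two parts over a curve, then the function equal to $\pm1$ on these parts is a parallel involution of $F$ along the curve. Where such curves meet, the geometry of the cover imposes relations on the involutions.

In \S\ref{sec-prelim} we show that, for suitable covers, a small Cohen--Macaulay module already yields an Ulrich bundle. In \S\ref{sec-extremal} we construct surfaces with $H^2=\sigma$ that do have Ulrich bundles. In \S\ref{sec-involutions} we encode $\Lambda$ by relations among involutions. In \S\ref{sec-cover} we construct a smooth cover that imposes these relations and whose algebra of functions acts on a trivial bundle with coefficients in $\Lambda$. The surface $X$ is a fiber product of the two constructions (\S\ref{sec-proofs}).

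\section{Setup and preliminaries}\label{sec-prelim}

We work over $\CC$. Semistability means slope semistability, and $\equiv$ denotes numerical equivalence. We write $\ell$ for the class of a line in $\PP^2$ and for its pullbacks.

We use the following facts about a fiber product of two smooth projective varieties over $\PP^2$. It is smooth after a general translation of one of the maps \cite{Kleiman}. It is connected if one map is surjective and the other is nonconstant \cite{FH}.

\begin{definition}
A smooth surface $Y$ with a very ample divisor $H$ is \defi{extremal} if it has an Ulrich bundle $U$ with
\[
\ch(U)\equiv\rk(U)\exp\bigl((K_Y+3H)/2\bigr).
\]
\end{definition}

In this case $0=\chi(U(-H))=\rk(U)(H^2-\sigma(Y))/8$, so $H^2=\sigma(Y)$.

\begin{notation}
For a coherent sheaf $P$ on $\PP^2$ and a real number $s$, put
\[
e_s(P)=\ch_2(P)-s\deg P+\tfrac12s^2\rk P.
\]
This is additive in exact sequences, and $e_{s+1}(P(1))=e_s(P)$.
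\end{notation}

\begin{lemma}\label{lem-bogomolov}
Let $(Y,H)$ be extremal and let $\pi:Y\to\PP^2$ be a finite linear projection. If $Q$ is a semistable torsion-free sheaf on $Y$ and $s=\mu(\pi_*Q)$, then $e_s(\pi_*Q)\le0$. Every Ulrich bundle on $Y$ is semistable with discriminant zero.
\end{lemma}

\begin{proof}
This is the computation in \cite{Anghel,AnghelACM}. Let $r=\rk Q$, let $\Delta=2rc_2-(r-1)c_1^2$ be its discriminant, and let $\alpha$ be the component of $c_1(Q)/r-K_Y/2$ orthogonal to $H$. Riemann--Roch on $Y$ and on $\PP^2$ gives
\[
e_s(\pi_*Q)=r\left(\frac{H^2-\sigma(Y)}8+\frac{\alpha^2}2-\frac{\Delta}{2r^2}\right).
\]
We have $\alpha^2\le0$ by the Hodge index theorem and $\Delta\ge0$ by the Bogomolov inequality. An Ulrich bundle has trivial direct image. It is therefore semistable and the left side vanishes, so $\Delta=0$.
\end{proof}

We need the following case of Simpson's correspondence \cite[\S3, Corollary~3.10]{Simpson}.

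\begin{theorem}[Simpson]\label{thm-simpson}
On smooth projective varieties there is a fully faithful tensor functor from semistable vector bundles with vanishing rational Chern classes to local systems. It commutes with pullback, including restriction to points.
\end{theorem}

If $F$ is an Ulrich bundle on an extremal surface, the theorem applies to $F^\vee\otimes F$. It gives a local system of algebras with fibers $\End(F_y)$, in which every endomorphism of $F$ along a smooth projective curve is parallel.

The next proof refines the comparison of lattices in \cite{OAI} by keeping track of the slope of each Harder--Narasimhan factor. The modifications in its first step are those of \cite{Chen,OAI}.

\begin{proposition}\label{prop-local}
Let $(Y,H)$ be extremal and let $f:X\to Y$ be a finite cover by a smooth surface. Suppose that $f_*\OO_X\otimes\OO_Y(L)$ is generically generated by global sections for a divisor $L$ with $L\cdot H<H^2$. If $\widehat R(X,f^*H)$ has a small Cohen--Macaulay module, then $(X,f^*H)$ has an Ulrich bundle.
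\end{proposition}

\begin{proof}
Fix a finite linear projection $\pi:Y\to\PP^2$ and let $A=\CC[[x_0,x_1,x_2]]$. The given module $M$ is free over $A$, say of rank $n$. Let $B$ be the blowup of $\Spec A$ at the closed point, with exceptional plane $\Pi$. Let $W$ be the base change to $A$ of the total space of $\OO_Y(-H)$. Then $W$ is finite over $B$, and $\Pi$ pulls back to the zero section $Y$. We view sheaves on $W$ as sheaves on $B$. Put $\cG=M\otimes_A\OO_B$. Away from $\Pi$, this is a module over $\OO_W$ and over the pullback of $f_*\OO_X$ to $W$.

{\bf Step 1.} Extend $\cG|_{B\setminus\Pi}$ to a reflexive $\OO_W$-module $\cF$. Its restriction to $Y$ is torsion-free. Measure slopes on $Y$ by $\mu(\pi_*(-))$, so that twisting by $H$ adds one. Suppose that the Harder--Narasimhan slopes of $\cF|_Y$ do not lie in an interval of length one. Let $Q$ be the quotient of least slope, with kernel $K$, and replace $\cF$ by $\ker(\cF\to Q)$. The new restriction is an extension of $K$ by $Q(H)$. The least slope increases and the greatest does not. Since slopes have bounded denominators, the process terminates.

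Lifting the Harder--Narasimhan filtration and twisting by multiples of $Y$ now gives a decreasing chain $(\cF_i)_{i\in\ZZ}$ of $\OO_W$-modules with $\cF_{i+l}=\cF_i(-Y)$ for some $l$. The quotients $Q_i=\cF_i/\cF_{i+1}$ are semistable sheaves on $Y$. Their slopes satisfy $s_i\le s_{i+1}$ and $s_{i+l}=s_i+1$.

{\bf Step 2.} Put $\cG_j=\cG(-j\Pi)$ and
\[
P_{ij}=\frac{\cF_i\cap\cG_j}{\cF_{i+1}\cap\cG_j+\cF_i\cap\cG_{j+1}}.
\]
For fixed $i$ these are the factors of a finite filtration of $\pi_*Q_i$. For fixed $j$ they are the factors of a finite filtration of $\OO_\Pi(j)^{\oplus n}$. Moreover, $P_{i+l,j+1}=P_{ij}(1)$. Let $r_i$ and $d_i$ be the rank and degree of $P_{i0}$. By Lemma~\ref{lem-bogomolov},
\[
0\ \ge\ \sum_{i=0}^{l-1}e_{s_i}(\pi_*Q_i)=\sum_{i\in\ZZ}e_{s_i}(P_{i0})=-\sum_is_id_i+\frac12\sum_is_i^2r_i.
\]
Each partial sum $\sum_{i\le k}d_i$ is the degree of a quotient of $\OO_\Pi^{\oplus n}$, so it is nonnegative. The total sum is zero. Summation by parts gives $\sum s_id_i\le0$. Hence $r_i=0$ unless $s_i=0$, and by periodicity $P_{ij}$ has rank zero unless $s_i=j$.

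Let $i_0$ be the least index with $s_{i_0}\ge0$. It follows that $\cF_{i_0}$ and $\cG$ agree at the generic point of $\Pi$. Thus $\OO_W$ preserves $\cG$ in codimension one, and hence everywhere, because $\cG$ is free over $\OO_B$. The restriction $F=\cG|_\Pi$ is an Ulrich bundle on $Y$.

{\bf Step 3.} Let $j\ge0$ be minimal such that $f_*\OO_X$ maps $\cG$ into $\cG(j\Pi)$. If $j\ge1$, we obtain a nonzero map $f_*\OO_X\otimes F\to F(-jH)$, and therefore a nonzero map $F(-L)\to F(-jH)$. This contradicts the semistability of $F$. So $j=0$, and $F$ is the direct image of an Ulrich bundle on $X$.
\end{proof}

\section{Construction of extremal surfaces}\label{sec-extremal}

In this section we prove the following statement.

\begin{proposition}\label{prop-extremal}
For every $k\ge1$ there are an extremal pair $(Y_1,H_1)$ and a surjective morphism $Y_1\to\PP^2$ such that $H_1-k\ell$ is very ample.
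\end{proposition}

\subsection{A Kummer cover}
Let $L_{ij}$ be the ten boundary curves of the quintic del Pezzo surface $\overline M_{0,5}$. They are $(-1)$-curves, and two of them meet when their index sets are disjoint. Forgetting the $i$th point gives a conic bundle with singular fibers $L_{jk}+L_{lm}$, where $\{i,j,k,l,m\}=\{1,\ldots,5\}$. The group $G=H_1(M_{0,5},\ZZ/7)\cong(\ZZ/7)^5$ is generated by the meridians $g_{ij}$ of the $L_{ij}$. Let $Y_0\to\overline M_{0,5}$ be the corresponding $G$-cover. It is Hirzebruch's surface of exponent $7$ for the complete quadrangle.

We recall its structure; see \cite{Hirzebruch,BC,Anghel}. The surface $Y_0$ is smooth. The reduced preimage $E_{ij}$ of $L_{ij}$ is a disjoint union of $49$ Fermat curves of degree $7$ and genus $15$. The stabilizer of each is generated by the meridians of the three boundary curves meeting $L_{ij}$, and each of these meridians has seven fixed points on it. The $i$th conic bundle lifts to a fibration $p_i:Y_0\to C_i$ over a plane Fermat curve, with connected nodal fibers. It is equivariant for a quotient $G\to G_i\cong(\ZZ/7)^2$ whose kernel is generated by the four $g_{ij}$.

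Put $h_i=p_i^*\OO(1)$ and $H_0=h_1+h_2+E_{12}$. Then $7H_0$ is numerically the pullback of the anticanonical class, and
\[
K_{Y_0}\equiv5H_0,\qquad H_0^2=5\cdot7^3,\qquad H_0\cdot h_1=2\cdot7^3,\qquad\sigma(Y_0)=13\cdot7^3.
\]
The divisor $H_0$ has degree $7$ on every component of every $E_{ij}$. Set $H=H_0+2h_1$, so that $H^2=\sigma(Y_0)$.

Contracting the four curves $L_{2j}$ gives the plane with its six lines. The seventh roots of their equations are sections of $H_0-h_2$, and map $Y_0$ onto a complete intersection in $\PP^5$. The surface $Y_0$ is the blowup of its cone points. Near each of them, $p_2$ is given by three generators of the maximal ideal. Thus
\begin{equation}\label{eq-embedding}
Y_0\hookrightarrow\PP^5\times C_2
\end{equation}
is an embedding, and $H$ is very ample.

\subsection{An invariant line bundle}
If the isomorphism class of a line bundle is $G$-invariant, then lifts of $g,g'\in G$ to the line bundle commute up to a seventh root of unity. We write this \defi{commutator form} additively, as an alternating form with values in $\ZZ/7$. It is additive under tensor products, and it vanishes for invariant divisors and for the canonical bundle.

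Let $P,Q$ be $7\times7$ matrices of order $7$ with $PQ=\zeta QP$, where $\zeta$ is a primitive seventh root of unity. Then $\det(x+yP+zQ)=x^7+y^7+z^7$. The cokernel of $x+yP+zQ:\OO(-1)^{\oplus7}\to\OO^{\oplus7}$ is a line bundle of degree $21$ on the Fermat curve. Conjugation by $P$ and $Q$ shows that it is invariant under $(\ZZ/7)^2$, with nonzero commutator form. Twisting by $\OO(-3)$ and taking powers, we realize every alternating form on $G_i$ by an invariant line bundle of degree zero on $C_i$.

Let $\omega_i$ be the form pulled back from $G_i$ with $\omega_i(g_{jk},g_{jl})=\sgn(i,j,k,l,m)$, and put $\omega=\sum_{i=1}^5i\,\omega_i$. Then $\omega$ is the commutator form of a numerically trivial line bundle on $Y_0$, and
\begin{equation}\label{eq-omega}
\omega(g_{jk},g_{jl})=\sgn(i,j,k,l,m)(i-m)\ne0,\qquad\omega(g_{jk},g_{lm})=0.
\end{equation}
Let $G'=\ker(G\to G_1)$ and $\rho=\sum_{k=2}^5k\,g_{1k}\in G'$. Substitution in \eqref{eq-omega} gives
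\begin{equation}\label{eq-radical}
\omega|_{G'}\ne0,\qquad\omega(\rho,G')=0,\qquad\omega(\rho,g_{23})=\pm1.
\end{equation}

\begin{lemma}\label{lem-fermat}
Let $C$ be a component of some $E_{ij}$. Let $N$ be a line bundle of degree $14$ on $C$ that is invariant under the stabilizer of $C$, with commutator form $\pm\omega$. Then $N$ has no cohomology.
\end{lemma}

\begin{proof}
Let $g,g'$ be the meridians of two boundary curves meeting $L_{ij}$. Suppose that $H^0(N)\ne0$. Since $\omega(g,g')\ne0$, a lift of $g$ has eigenvectors in $H^0(N)$ with seven distinct eigenvalues. At each of the seven fixed points of $g$, their orders of vanishing are distinct, so they add up to at least $21$. This gives $7\cdot14\ge7\cdot21$, which is false. Hence $H^0(N)=0$, and $\chi(N)=0$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem-semistable}
Let $M\equiv3H_0+h_1$ be an invariant line bundle with commutator form $\pm\omega$. Then $R^1p_{1*}M=0$, and $p_{1*}M$ is semistable with Euler characteristic zero.
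\end{lemma}

\begin{proof}
Since $M\equiv(K_{Y_0}+H)/2$, we have $\chi(M)=0$. Put $N=M(-E_{12})$. The degree of $M$ on each component of $E_{12}$ is $28$, so $\chi(N)=-49\cdot14$.

Write a singular fiber of $p_1$ as $F'+F''$, where the two parts lie over the two components of the singular conic and $F'$ meets $E_{12}$. Each part is a disjoint union of Fermat curves. Both $N|_{F'}$ and $N(-F')|_{F''}$ have degree $14$ on every component. By Lemma~\ref{lem-fermat}, $N$ has no cohomology on the singular fibers. Therefore $p_{1*}N=0$, and $R^1p_{1*}N$ is a torsion sheaf of length $49\cdot14$. A smooth fiber $F$ has $49$ translates under $G$, so
\begin{equation}\label{eq-theta}
h^1(F,N)\le14.
\end{equation}

Suppose that $H^1(F,M)\ne0$ for some fiber $F$. Then $F$ is smooth. Let $V$ be a nonzero eigenspace of a lift of $\rho$ in $H^0(F,K_F-M)$. By \eqref{eq-radical}, the lifts of $G'$ preserve $V$ and $\dim V\ge7$. The curve $F$ covers $\PP^1$ with branch points $t_2,\ldots,t_5$, and the four functions $((t-t_k)/(t-t_2))^{1/7}$ are sections of $\OO_F(E_{12})$. They have distinct eigenvalues under $\rho$. Multiplying $V$ by them gives $h^0(F,K_F-N)\ge28$, contrary to \eqref{eq-theta}. Thus $R^1p_{1*}M=0$, and $p_{1*}M$ has rank $E_{12}\cdot F=49$.

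The maximal destabilizing subsheaf of $p_{1*}M$ is preserved by all lifts of $G$. By \eqref{eq-radical}, a lift of $g_{23}$ permutes the seven eigensheaves of a lift of $\rho$ transitively, and each has rank at least seven. The subsheaf therefore has rank $49$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-extremal}]
Choose $M$ as in Lemma~\ref{lem-semistable}. The lemma also applies to $M'=K_{Y_0}+H-M$, and relative duality gives
\[
Rp_{1*}M(-H)=(p_{1*}M')^\vee\otimes K_{C_1}[-1].
\]
By a theorem of Faltings \cite{Faltings}, every semistable bundle on a curve has a tensor product with some nonzero bundle $V$ that has no cohomology. Apply this to $p_{1*}M\oplus((p_{1*}M')^\vee\otimes K_{C_1})$. Then $\deg V=0$, and $U=M(H)\otimes p_1^*V$ shows that $(Y_0,H)$ is extremal.

Put $m=k+1$. For $i=1,2$, base change $Y_0\to C_i\subset\PP^2$ by a general endomorphism $\phi_i$ of $\PP^2$ with $\phi_i^*\OO(1)=\OO(m)$. We obtain a smooth connected surface $Y_1$, finite over $Y_0$, that maps onto $C_1'\times C_2'$, where $C_i'=\phi_i^{-1}(C_i)$. Let $H_1$ be the pullback of $H$.

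There is an Ulrich bundle for $\OO(m)$ on $\PP^2$ \cite[Corollary~5.7]{ES03}. Its direct image under $\phi_i$ is trivial, and its slope $3(m-1)/2$ is half the degree of the ramification divisor. Tensor the pullback of $U$ with the pullbacks of its restrictions to the curves $C_1'$ and $C_2'$. By the projection formula and the ramification formula, the result shows that $(Y_1,H_1)$ is extremal.

Write $h_i=mh_i'$ on $Y_1$. Three general sections of $h_1'+h_2'$ on $C_1'\times C_2'$ give a surjection $Y_1\to\PP^2$. Finally,
\[
H_1-k\ell=(H_0-h_2)+(k+2)h_1'+h_2'
\]
is very ample by \eqref{eq-embedding}.
\end{proof}

\section{Presenting an algebra by involutions}\label{sec-involutions}

\begin{definition}
A \defi{system} is a finite set of variables, each satisfying $a^2=1$, together with finitely many relations of two kinds:
\begin{enumerate}
\item \defi{product relations} $ab=\epsilon c$, where $\epsilon=\pm1$;
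\item \defi{linear relations} $c=\alpha a+\beta b$, where $\alpha,\beta\in\CC^*$ and $\alpha^2+\beta^2=1$.
\end{enumerate}
Let $\cA$ be the $\CC$-algebra with this presentation. The system is \defi{tripartite} if its variables are divided into sets $\cU,\cV,\cX$ so that the following conditions hold. Every product relation has the form $uv=\epsilon x$ with $(u,v,x)\in\cU\times\cV\times\cX$, and each pair $(u,v)$ occurs at most once. The linear relations involve pairwise disjoint triples in $\cX$. Each member of a triple occurs in exactly one product relation, and these three product relations have no variable in common with one another.
\end{definition}

In a product relation $a$ and $b$ commute, and in a linear relation they anticommute. Systems with only product relations correspond to solution groups of linear systems. The first step below follows the idea of Slofstra's encoding of conjugacy relations in such groups \cite{Slofstra}.

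\begin{proposition}\label{prop-system}
For every finitely presented algebra $\Lambda$ there is a tripartite system with a homomorphism $\cA\to\Mat_n(\Lambda)$, such that $\Lambda$ has a nonzero finite-dimensional module whenever $\cA$ has one.
\end{proposition}

\begin{proof}
{\bf Step 1.} Call a condition on the variables expressible if it is implied by finitely many new variables and relations, chosen so that every solution in an algebra $B$ satisfying the condition extends to a solution in a matrix algebra over $B$. We show that every relation $a_1\cdots a_l=1$ is expressible.

We can introduce variables for $1$ and $-a$. Commutation of $a$ and $b$ is expressed by introducing $ab$, and anticommutation by introducing $(a+b)/\sqrt2$. In particular, we may adjoin a new anticommuting pair $\sX,\sZ$ that commutes with all previous variables.

If $z$ commutes with $a$, let $c_z(a)$ be the involution equal to $a$ where $z=1$ and to $1$ where $z=-1$. To introduce it, adjoin a new pair and put $p=(a\sZ+\sX)/\sqrt2$ and $q=(a\sZ-\sX)/\sqrt2$. Then $(p+zq)/\sqrt2$ equals $a\sZ$ where $z=1$ and $\sX$ where $z=-1$. It commutes with the same expression for $a=1$, and their product is $c_z(a)$.

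With another new pair, the relation $cac=b$ says that $c_{\sZ}(a)c_{-\sZ}(b)$ commutes with $c\sX$. So conjugation is expressible. With one more new pair, $a_1\cdots a_l=1$ says that conjugating $\sX$ successively by $c_{\sZ}(a_l),\ldots,c_{\sZ}(a_1)$ returns $\sX$.

{\bf Step 2.} We now use words and linear relations freely. Take variables $\sX_k,\sY_k,\sZ_k$ for $k=1,2$, which anticommute for equal $k$ and commute for different $k$. Require that $\sX_1\sY_1\sZ_1=\sX_2\sY_2\sZ_2$ and that this element is central. On a finite-dimensional simple module it acts by $\pm\sqrt{-1}$. Transposing all the variables preserves the relations and changes this sign. We may therefore assume that the module is $\CC^4\otimes V$, with these variables acting as the standard Pauli matrices.

The fifteen nontrivial Pauli products span $\mathfrak{sl}_4$, and each is proportional to $QQ'$ for two anticommuting Pauli products. Hence the elements $Q(\alpha Q+\beta Q')$ with $\alpha^2+\beta^2=1$ generate $\SL_4(\CC)$. After adding variables, we can thus write any given element of $\SL_4(\CC)$ as a word.

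Present $\Lambda$ by relations of the forms $a+b=c$, $ab=c$ and $a=\lambda$ with $\lambda\in\CC$. For each generator $a$, take a variable $w_a$ and put $u_a=w_a\diag(1,-1,1,-1)$. Require that $u_a$ commutes with finitely many elements of $\SL_4(\CC)$ spanning the centralizer of the matrix unit $e_{12}$. This forces $u_a=1\otimes p+e_{12}\otimes a'$ with $p,a'\in\End V$ and $p$ invertible. Require also that conjugation by $\diag(2,1,1,\frac12)$ takes $u_a$ to $u_a^2$. This forces $p=1$.

The relations of $\Lambda$ among the $a'$ are now word relations. We use $u_au_b=u_c$ for sums and $u_a=1+\lambda e_{12}$ for constants. For products we use
\[
[1+ae_{12},1+be_{23}]=1+abe_{13},
\]
after conjugating by signed permutation matrices. Conversely, $u_a=1+ae_{12}$ gives a solution in $\Mat_4(\Lambda)$. With Step~1, we obtain a system with all the required properties except that it need not be tripartite.

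{\bf Step 3.} Take new variables with $u_0v_0=x_0$, and a variable $x_a$ for each old variable $a$. A $\cU$-copy of $a$ is a new variable $u$ with $uv_0=x_a$, and a $\cV$-copy is a new variable $v$ with $u_0v=x_a$. Introduce one copy of each kind for every $a$. Replace $ab=\epsilon c$ by $uv=\epsilon x_c$, using new copies $u$ of $a$ and $v$ of $b$. For each variable $a$ in a linear relation, take a new $\cU$-copy $u$, a new variable $v$ with $u_0v=x_0$, and a new variable $x=uv$. Impose the linear relation on the three resulting variables $x$.

This system is tripartite. In it $u_0$ and $v_0$ are central, and the elements $x_ax_0$ solve the old system. Conversely, a solution of the old system gives one of the new system with $u_0=v_0=1$.
\end{proof}

\section{Construction of the cover}\label{sec-cover}

Fix a tripartite system with algebra $\cA$. We write $a\sim b$ if the variables $a$ and $b$ occur in a common relation.

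\begin{proposition}\label{prop-cover}
There are a blowup $\widetilde\PP\to\PP^2$ of a finite set $\Sigma$, with exceptional divisor $E$, and finite covers of smooth connected surfaces
\[
X_0\xrightarrow{\ f_0\ }S\longrightarrow\widetilde\PP
\]
with the following properties.
\begin{enumerate}
\item For $k\gg0$, the divisor $k\ell-E$ is very ample on $X_0$ and on $S$.
\item There is a line bundle $\theta$ on $S$ with $\theta^{2}\cong K_{S/\widetilde\PP}$ whose direct image on $\widetilde\PP$ is trivial.
\item The preimage $S^\circ\subset S$ of the complement of a general line is simply connected.
\item There is a homomorphism of $\OO_S$-algebras $f_{0*}\OO_{X_0}\to\Mat_n(\cA)\otimes\OO_S$.
\item For each variable $a$ there are a smooth connected curve $R_a\subset S$ and a regular function $\varphi_a$ on $f_0^{-1}(R_a)$ with $\varphi_a^2=1$.
\item For each relation $uv=\epsilon x$ there is a point of $R_u\cap R_v\cap R_x\cap S^\circ$ over which $\varphi_u\varphi_v=\epsilon\varphi_x$.
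\item For each relation $x''=\alpha x+\beta x'$ there is a smooth rational curve $\Gamma\subset S^\circ$ meeting $R_x,R_{x'},R_{x''}$ at points $P,P',P''$, such that
\[
\varphi_{x''}(P'')=\alpha\varphi_x(P)+\beta\varphi_{x'}(P')
\]
under every $\OO_\Gamma$-algebra homomorphism $f_{0*}\OO_{X_0}|_\Gamma\to\Mat_r(\OO_\Gamma)$.
\end{enumerate}
\end{proposition}

We first construct singular models $\overline X_2\to\overline X_1\to\overline S\to\PP^2$. On these surfaces $\OO(1)$ is the ample pullback of $\OO_{\PP^2}(1)$. We often use the following consequence of Serre vanishing. If $\bigoplus_i\cF_i\otimes\cG_i\to\mathcal H$ is a surjection of coherent sheaves, then the products $H^0(\cF_i(d))\cdot H^0(\cG_i(d))$ span $H^0(\mathcal H(2d))$ for $d\gg0$.

\subsection{Double covers}

\begin{definition}
A \defi{nodal cover} is a normal integral surface $\overline X$ with a finite map to $\PP^2$ such that, whenever $p\in\PP^2$ lies under a singular point, the map at each point above $p$ is either \'etale or analytically the double cover $y^2=\xi\eta$, where $\xi,\eta$ are local coordinates at $p$.
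\end{definition}

\begin{lemma}\label{lem-branch}
Let $\overline X$ be a nodal cover. Let $\fa\ne0$ be an ideal sheaf with zero set $T$ such that $\fa(2d)$ is globally generated, and let $s^0\in H^0(\OO(2d))$. Suppose that the set $Q$ of zeros of $s^0$ on $T$ is finite and nonempty, and that $\overline X\to\PP^2$ is \'etale over the image of $Q$. Suppose that, for $q\in Q$, the set $s^0+\fa_q$ lies in $\fm_q^2$ and contains an element with nondegenerate Hessian. Then, for general $s\in s^0+H^0(\fa(2d))$, the curve $s=0$ avoids the singular points of $\overline X$ and is smooth outside $Q$, and $y^2=s$ defines a nodal cover.
\end{lemma}

\begin{proof}
The curve meets $T$ exactly in $Q$, where it has nodes. A general $s$ is nonzero at any given finite set of points outside $Q$. We apply this to the singular fibers of $\overline X\to\PP^2$ and to the fibers that meet $Q$. Bertini's theorem gives smoothness outside $T$.
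\end{proof}

The next identity is the Clifford construction used for matrix factorizations, as in \cite{HUB}. What matters here is that the entries need not be scalars.

\begin{lemma}\label{lem-clifford}
Let $D,\alpha_1,\beta_1,\ldots,\alpha_m,\beta_m$ be commuting elements of an algebra. Let $e_j$ and $\iota_j$ be the wedge and contraction operators on $\bigwedge\CC^m$, and let $\tau$ be the parity operator. Then
\[
\Phi=D\otimes\tau+\sum_j(\alpha_j\otimes e_j+\beta_j\otimes\iota_j)\quad\text{satisfies}\quad\Phi^2=D^2+\sum_j\alpha_j\beta_j.
\]
\end{lemma}

\begin{proof}
We have $\tau^2=1$, $e_j^2=\iota_j^2=0$ and $e_j\iota_j+\iota_je_j=1$. All other pairs anticommute.
\end{proof}

\subsection{Separating the curves}
Choose general lines $C_w\subset\PP^2$ for $w\in\cU\cup\cV$. Attach the point $C_u\cap C_v$ to the relation $uv=\epsilon x$, and attach a general point to each linear relation. For $x\in\cX$, choose a smooth curve $C_x$ that passes through the points attached to the relations containing $x$, and through no other attached point. We take these curves distinct, and we take a line if $x$ occurs in a linear relation.

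For each pair of distinct variables $a\not\sim b$, fix an ordering. Let $F_{ab}$ be an equation of $C_a+C_b$ and let $G_{ab}$ be a general form of the same degree. Define $\overline S$ as the fiber product of the double covers
\[
y_{ab}^2=(G_{ab}-F_{ab})(G_{ab}+F_{ab}).
\]
The branch curve is nodal with smooth components, and it avoids the attached points. The surface $\overline S$ is a nodal cover, with nodes above the points $F_{ab}=G_{ab}=0$.

Let $R_a$ be the part of the preimage of $C_a$ on which $y_{ab}=G_{ab}$ for the pairs where $a$ comes first, and $y_{ba}=-G_{ba}$ for the pairs where it comes second. It is the fiber product of the remaining double covers of $C_a$. These have nonempty, disjoint, reduced branch divisors, so $R_a$ is smooth and connected. If $a\not\sim b$, then $R_a\cap R_b=\emptyset$, because $G_{ab}$ does not vanish on $C_a\cap C_b$. For the three variables in a relation, the sign conditions concern different coordinates. Their three curves therefore have a common point above the attached point.

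\begin{notation}
Put $Z_\cU=\sum_{u\in\cU}R_u$, $Z_\cV=\sum_{v\in\cV}R_v$ and $Z=Z_\cU+Z_\cV$. Each of $Z_\cU$ and $Z_\cV$ is a disjoint union of curves. Twice any Weil divisor on $\overline S$ is Cartier. Put $W_\cU=4Z_\cU$, $W_\cV=4Z_\cV$ and $W=4Z$.

A \defi{block} is the triple of a linear relation, or a single variable of $\cX$ that lies in no triple. For a block $\gamma$, let $V_\gamma$ be the vector space spanned by its variables, modulo the linear relation if there is one. It has a nondegenerate quadratic form $q_\gamma$ with $h^2=q_\gamma(h)$ in $\cA$. Let $T_\gamma$ be the union of the curves $R_x$ with $x\in\gamma$ and the finite sets $R_u\cap R_v$ for the relations $uv=\epsilon x$ with $x\in\gamma$. The $T_\gamma$ are pairwise disjoint, and their union $T$ contains $Z_\cU\cap Z_\cV$.
\end{notation}

\subsection{The first double cover}
Put
\[
\fa_\cU=\mathcal I_T\mathcal I_{W_\cU},\qquad\fa_\cV=\mathcal I_T\mathcal I_{W_\cV},\qquad\fa=\fa_\cU^2+\fa_\cV^2.
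\]
The zero set of $\fa$ is $T$, so $\mathcal I_T^m\subset\fa$ for some $m$. Let $\mathcal P_\gamma\subset V_\gamma\otimes\OO_{\overline S}$ be the sheaf of sections with the following properties. For $x\in\gamma$, they are multiples of $x$ on $R_x$, and on $4R_w$ whenever $w\in\cU\cup\cV$ and $w\sim x$. They vanish on $4R_w$ for all other $w\in\cU\cup\cV$.

For $e\gg0$, choose a general $h_\gamma\in H^0(\mathcal P_\gamma(e))$ and a product $z_\gamma$ of $m$ general sections of $\mathcal I_{T_\gamma}(e)$. Put $z=\prod z_\gamma$ and $D_0=\sum(z/z_\gamma)h_\gamma$, a section with coefficients in $\cA$. Then $z$ lies in $\fa$, and the cross terms in $D_0^2$ are divisible by $z$:
\[
D_0^2=\sum_\gamma(z/z_\gamma)^2q_\gamma(h_\gamma)+z\Psi.
\]
The section $\Psi$ commutes with $D_0$. Take $d\gg0$ and a general scalar section $t$ such that $D=tD_0$ has degree $d$. Let $s^0=t^2\sum(z/z_\gamma)^2q_\gamma(h_\gamma)$.

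We check the hypotheses of Lemma~\ref{lem-branch}. Near $T_\gamma$ and modulo $\fa$, we have $D=t(z/z_\gamma)h_\gamma$. Write $D|_{R_x}=c_xx$, so that $s^0|_{R_x}=c_x^2$. Except where two curves of a triple cross, $\mathcal P_\gamma$ contains the relevant constant section $x$ near each point of $T_\gamma$. By Bertini's theorem, the zeros of $s^0$ on $T$ are therefore of two kinds.

The first kind consists of simple zeros of the $c_x$, which avoid any prescribed finite set. There $\fa$ is generated by the square of a local equation of $R_x$. The second kind consists of the crossings of curves in a triple. Near such a point, choose linear coordinates with values in $V_\gamma$ that send the line $C_x$ to $\CC x$ for each $x\in\gamma$. They give a local section of $\mathcal P_\gamma$. Hence a general $h_\gamma$ vanishes there with invertible linear part.

Thus Lemma~\ref{lem-branch} applies. Call the set of zeros $Q_1$; it is disjoint from $Z$. Let $\overline X_1$ be the nodal cover $y_1^2=s_1$, for a general $s_1\in s^0+H^0(\fa(2d))$.

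Since $d\gg0$, we can write
\[
s_1-D^2=(s_1-s^0)-t^2z\Psi=\sum_j\alpha_j\beta_j,
\]
where $\alpha_j$ and $\beta_j$ have degree $d$ and the indices are of two types. For an index of type $\cU$, the section $\alpha_j$ is a scalar in $\fa_\cU$, and $\beta_j$ is a scalar in $\fa_\cU$ times either $1$ or $\Psi$. Indices of type $\cV$ are defined in the same way. Lemma~\ref{lem-clifford} gives a matrix $\Phi_1$ of sections of $\cA\otimes\OO(d)$ with
\begin{equation}\label{eq-phi1}
\Phi_1^2=s_1,\qquad\Phi_1(q)=0\quad(q\in Q_1).
\end{equation}

Write $\tau=\tau_\cU\tau_\cV$, where the factors are the parity operators for the two types of indices. Define $J_\cU=u\otimes\tau_\cU$ on $4R_u$ and $J_\cV=v\otimes\tau_\cV$ on $4R_v$.

\begin{lemma}\label{lem-commute}
The involution $J_\cU$ commutes with $\Phi_1$ on $W_\cU$, and $J_\cV$ commutes with $\Phi_1$ on $W_\cV$. On the finite scheme $4R_u\cap4R_v$ belonging to a relation $uv=\epsilon x$, there is an invertible scalar section $c$ with
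\[
D=cx,\qquad s_1=c^2,\qquad J_\cV=\epsilon(\Phi_1/c)J_\cU.
\]
\end{lemma}

\begin{proof}
On $4R_u$, the section $D_0$ involves only variables $x\sim u$, so it commutes with $u$. Since $z$ is a nonzerodivisor on $4R_u$, so does $\Psi$. The terms of type $\cU$ in $\Phi_1$ vanish there, and the other terms commute with $\tau_\cU$. The same argument applies to $v$. On the intersection $\fa_\cU$ and $\fa_\cV$ vanish, so $\Phi_1=cx\otimes\tau$, while $J_\cU J_\cV=\epsilon x\otimes\tau$.
\end{proof}

\subsection{The second double cover}
Let $\cE$ be the sheaf of matrices over $\cA\otimes\OO_{\overline S}$ that commute with $\Phi_1$. It is a quasi-coherent algebra on $\overline X_1$, where $y_1$ acts by $\Phi_1$.

Near every point of $Z$ there is a matrix $\Theta$ with $\Phi_1\Theta+\Theta\Phi_1=1$. Indeed, take $\Phi_1/2s_1$ if $s_1$ is a unit, and otherwise take $\partial\Phi_1/\partial s_1$ for a derivation such that $\partial s_1$ is a unit. The map $b\mapsto\Phi_1b\Theta+b\Theta\Phi_1$ is a projection onto the commutant of $\Phi_1$, and it remains so on any closed subscheme. Hence $\cE|_W$ is the full commutant of $\Phi_1|_W$.

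Let $W_1$ and $Z_1$ be the preimages of $W$ and $Z$ in $\overline X_1$. Over $W_\cU\cap W_\cV$, the function $\epsilon y_1/c$ is locally constant with values $\pm1$. Use it to glue the trivial line bundles on the preimages of $W_\cU$ and $W_\cV$. We obtain a line bundle $\eta$ on $W_1$ with $\eta^2=\OO_{W_1}$. By Lemma~\ref{lem-commute}, $J_\cU$ and $J_\cV$ glue to a section
\[
J\in H^0(W_1,\cE|_{W_1}\otimes\eta),\qquad J^2=1.
\]

Take $d'\gg0$ and a general $t'\in H^0(W_1,\eta(d'))$. The image of $J:\eta\to\cE|_{W_1}$ lies in the image of a coherent subsheaf of $\cE$. By Serre vanishing, $t'J$ therefore lifts to $D'\in H^0(\cE(d'))$, and $t'^2$ lifts to $s'\in H^0(\OO_{\overline X_1}(2d'))$. Let $z'$ be the canonical section of the pullback of $\OO(2Z)$. Then
\[
D'^2=s'+z'^2\Psi',\qquad\Psi'\in H^0(\cE(2d')(-W_1)),
\]
and $\Psi'$ commutes with $D'$.

Take $e'\gg0$ and a general $t''\in H^0(\OO_{\overline X_1}(e'))$. The set $Q_2$ of zeros of $t't''$ on $Z_1$ consists of simple zeros that avoid any prescribed finite set. Since $s_1$ is general, $\overline X_1\to\PP^2$ is \'etale over the general point of each line $C_w$. So Lemma~\ref{lem-branch} applies to $t''^2s'$ and $\mathcal I_{Z_1}^2$. Let $\overline X_2$ be the nodal cover $y_2^2=s_2$, for a general
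\[
s_2\in t''^2s'+H^0(\mathcal I_{Z_1}^2(2d'+2e')).
\]

Write $t''^2=\sum a_jb_j$, with $a_j$ a section of $\OO(e'+d')(-2Z)$ and $b_j$ a section of $\OO(e'-d')(2Z)$ on $\overline X_1$. Then
\[
s_2-(t''D')^2=(s_2-t''^2s')-\sum_j(z'a_j)(z'b_j\Psi').
\]
The first term on the right is a sum of products of two sections of $\mathcal I_{Z_1}(d'+e')$. All the factors thus have degree $d'+e'$, vanish on $Z_1$, and commute with each other and with $D'$. Lemma~\ref{lem-clifford} gives a matrix $\Phi_2$ of sections of $\cE(d'+e')$ with
\begin{equation}\label{eq-phi2}
\Phi_2^2=s_2,\qquad\Phi_2\equiv0\pmod{\fm_q\cE}\quad(q\in Q_2).
\end{equation}

\subsection{Resolving the nodes}

\begin{proof}[Proof of Proposition~\ref{prop-cover}]
Let $\Sigma\subset\PP^2$ be the image of the singular set of $\overline X_2$. Let $X_0$ and $S$ be the blowups of $\overline X_2$ and $\overline S$ at the reduced preimages of $\Sigma$. The two local models in the definition of a nodal cover show that $X_0$ and $S$ are smooth and finite over $\widetilde\PP$. They also show that the tautological line bundle of each blowup is the pullback of $\OO(-E)$. This proves (1). Both surfaces are normalizations of $\widetilde\PP$, so there is a finite map $f_0:X_0\to S$.

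Each pencil $(G_{ab}-F_{ab}:G_{ab}+F_{ab})$ is a morphism $\widetilde\PP\to\PP^1$, and $S$ is the fiber product of the pullbacks of the squaring map $\PP^1\to\PP^1$. For the squaring map, $\OO(1)$ has trivial direct image and its square is the relative canonical bundle. The tensor product of these line bundles proves (2).

The complement of the branch curve of $\overline S$ and a general line has abelian fundamental group, because their union is nodal \cite{Deligne}. This group is freely generated by the meridians $\mu_{ab}^\pm$ of the curves $G_{ab}\pm F_{ab}=0$. The subgroup belonging to $\overline S$ is generated by the elements $2\mu_{ab}^+$ and $\mu_{ab}^++\mu_{ab}^-$. These are meridians of ramification curves and of exceptional curves in $S^\circ$, so they vanish in $\pi_1(S^\circ)$. Since the subgroup surjects onto $\pi_1(S^\circ)$, we obtain (3).

Sending $y_i$ to $\Phi_i$ defines a homomorphism from $\OO_{\overline X_2}$ to matrices over $\cA\otimes\OO_{\overline S}$. We check that it extends to $X_0$ after henselizing $\PP^2$ at a point of $\Sigma$, which separates the points above it. Let $\xi$ be a local equation of $E$. The only additional generators of $\OO_{X_0}$ over $\OO_S$ are $y_i/\xi$ on the pieces above points of $Q_i$. Their images are regular by \eqref{eq-phi1} and \eqref{eq-phi2}. This proves (4).

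Replace the curves $R_a$ by their proper transforms. Let $t'_w$ be $t'$ in the given trivialization of $\eta$ over $R_w$, and put
\[
\varphi_x=y_1/c_x\quad(x\in\cX),\qquad\varphi_w=y_2/(t'_wt'')\quad(w\in\cU\cup\cV).
\]
These functions have square $1$. The denominators have only simple zeros, at points of $Q_1$ and $Q_2$ respectively, and there the numerators are divisible by $\xi$. This proves (5). Above a common point of $R_u,R_v,R_x$ we have $t'_v=\epsilon(y_1/c_x)t'_u$, which gives (6).

For (7), let $\Gamma$ be the exceptional curve above a common point $q\in\overline S$ of the three curves. Then $y_1/\xi$ defines a section of $f_{0*}\OO_{X_0}|_\Gamma\otimes\OO_\Gamma(1)$. A homomorphism to $\Mat_r(\OO_\Gamma)$ takes it to a linear map $T_q\overline S\to\Mat_r(\CC)$. The linear part of $D$ identifies $T_q\overline S$ with $V_\gamma$. Under this identification, the linear map sends $x,x',x''$ to $\varphi_x(P),\varphi_{x'}(P'),\varphi_{x''}(P'')$. The relation follows.
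\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-universal}]
Choose a tripartite system for $\Lambda$ by Proposition~\ref{prop-system}, and construct $X_0\to S$ by Proposition~\ref{prop-cover}.

{\bf Step 1.} We define $X$. Choose $k$ such that $k\ell-E$ is very ample on $X_0$ and $S$, and $f_{0*}\OO_{X_0}\otimes\OO(k\ell)$ is generically generated by global sections. By Proposition~\ref{prop-extremal}, there is an extremal pair $(Y_1,H_1)$ with a surjection $g:Y_1\to\PP^2$ such that $H_1-2k\ell$ is very ample.

Choose a compact connected polyhedron $K_0\subset S^\circ$ that contains the points and the curves $\Gamma$ from parts (6) and (7) of Proposition~\ref{prop-cover}. For each $a$, require also that $K_0$ contains paths in $R_a$ joining all the points chosen on $R_a$. Since $S^\circ$ is simply connected, every loop in $K_0$ contracts in a fixed compact set $K_1\subset S^\circ$.

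The image of $K_1$ is a compact subset of an affine plane, so a projective transformation can move it into any ball. After composing $g$ with a projective transformation, we may assume that $g$ has a holomorphic section near this image. This condition is open in the classical topology. We may therefore also assume that $g$ is finite \'etale over $\Sigma$, that the curves $Y_1\times_{\PP^2}R_a$ are smooth, and that
\[
Y=Y_1\times_{\PP^2}S,\qquad X=Y_1\times_{\PP^2}X_0
\]
are smooth connected surfaces. Let $f:X\to Y$ be the base change of $f_0$. On both surfaces put
\[
H=H_1-E=(H_1-2k\ell)+(k\ell-E)+k\ell.
\]
Both $H$ and $H-k\ell$ are very ample on $X$ and on $Y$.

{\bf Step 2.} We construct $\kappa$. Let $U_1$ be an Ulrich bundle showing that $(Y_1,H_1)$ is extremal, and put $U=U_1(-E)\otimes\theta$ on $Y$. The surface $Y$ is finite and flat over the blowup of $Y_1$ at $g^{-1}(\Sigma)$. The direct images of $U(-H)$ and $U(-2H)$ on this blowup are sums of copies of $U_1(-H_1)$ and $U_1(-2H_1+E)$, respectively. They have no cohomology. Since $K_Y=K_{Y_1}+E+2\theta$, the bundle $U$ shows that $(Y,H)$ is extremal.

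By Proposition~\ref{prop-cover}(4) and Proposition~\ref{prop-system}, the algebra $f_*\OO_X$ acts on $\OO_Y\otimes\Lambda^{n}$ for some $n$, commuting with right multiplication by $\Lambda$. It therefore acts on $U\otimes\Lambda^n$. Choose a finite linear projection $Y\to\PP^2$, and let $\pi$ be its composite with $f$. The direct image of $U\otimes\Lambda^n$ is $\OO_{\PP^2}\otimes\Lambda^N$ for some $N$. The action of $\pi_*\OO_X$ on it is the homomorphism $\kappa$.

If $V\ne0$ is a finite-dimensional $\Lambda$-module, then $\kappa$ makes $\OO_{\PP^2}\otimes V^N$ the direct image of a sheaf on $X$. This sheaf is Cohen--Macaulay, so it is an Ulrich bundle. Thus $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$.

{\bf Step 3.} Assume (4). Since $k\ell\cdot H<H^2$, Proposition~\ref{prop-local} gives an Ulrich bundle on $X$. Its direct image $F$ is an Ulrich bundle on $Y$, say of rank $r$, with an action of $f_*\OO_X$. By Lemma~\ref{lem-bogomolov} and Theorem~\ref{thm-simpson}, the algebras $\End(F_y)$ form a local system. Each $\varphi_a$ acts as an involution of $F$ along the smooth curve $Y_1\times_{\PP^2}R_a$, and this involution is parallel.

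The local section of $g$ lifts $K_1$ to $Y$. Hence the local system is constant on the lift of $K_0$, and we identify it there with $\Mat_r(\CC)$. Each $\varphi_a$ takes a single value at the points chosen on $R_a$. These matrices satisfy the product relations by Proposition~\ref{prop-cover}(6). On the lift of each rational curve $\Gamma$, the bundle $F^\vee\otimes F$ is trivialized by its parallel sections. The matrices therefore satisfy the linear relations by Proposition~\ref{prop-cover}(7). Thus $\CC^r$ is an $\cA$-module, and Proposition~\ref{prop-system} gives (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Apply Theorem~\ref{thm-universal} to the Weyl algebra
\[
\Lambda=\CC\langle x,\partial\rangle/(\partial x-x\partial-1).
\]
Taking traces shows that it has no nonzero finite-dimensional module. This proves (1).

Let $\Lambda$ act on $\CC[x]$, and let $V_j\subset\CC[x]^N$ be the space of vectors of degree at most $j$. Since $\pi_*\OO_X$ is coherent, there is an integer $b$ such that $\kappa(\pi_*\OO_X)$ maps $\OO_{\PP^2}\otimes V_j$ into $\OO_{\PP^2}\otimes V_{j+b}$ for every $j$. For $j\ge b$, the $\pi_*\OO_X$-module generated by $\OO_{\PP^2}\otimes V_j$ lies between these two trivial bundles. As an $\OO_{\PP^2}$-module it is therefore $(\OO_{\PP^2}\otimes V_j)\oplus T_j$, where $T_j$ is the image of
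\[
\pi_*\OO_X\otimes(V_j/V_{j-b})\longrightarrow\OO_{\PP^2}\otimes(V_{j+b}/V_j).
\]
Up to isomorphism, the source and target of this map do not depend on $j$. Hence the $T_j$ form a bounded family, and so do the vector bundles $B_j=T_j^{\vee\vee}$.

The double dual $(\OO_{\PP^2}\otimes V_j)\oplus B_j$ is still a $\pi_*\OO_X$-module. Since it is locally free on $\PP^2$ and $X$ is smooth, it is the direct image of a vector bundle $E_j$. This proves (2), with $a_j=N(j+1)$.
\end{proof}

\end{document}
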